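# Characteristic cycles of étale sheaves: involutivity modulo $p$ and exponential sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the characteristic cycle of an étale sheaf on a smooth variety of characteristic $p$. Our main result is that every non-Lagrangian component has multiplicity divisible by $p$. We deduce that, for large $p$, the characteristic cycle of a family of exponential sums is the reduction of that of the corresponding holonomic $\mathscr D$-module.

**Contents.** Introduction. 1. Definitions and notations. 2. Radii of convergence and the local theorem. 3. Involutivity modulo $p$. 4. The characteristic cycle of an exponential sum. 5. Some counterexamples.

## Introduction

According to an analogy going back to Pierre Deligne, a wildly ramified étale sheaf should behave like a differential equation with irregular singularities (cf. [DMR07], [Katz90a]). The Artin–Schreier sheaf $\mathscr L_\psi$ corresponds to the exponential, and the Swan conductor to the irregularity. A family of exponential sums corresponds to the Gauss–Manin system of the analogous integrals. In higher dimension, the ramification is recorded on both sides by a characteristic cycle in the cotangent bundle.

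The étale characteristic cycle was constructed by Beilinson [Bei16] and Saito [Sai17b], after work of Deligne, Laumon, Kato [Kato94] and Abbes–Saito [AS02]. It lacks one basic property of its model. The characteristic variety of a holonomic $\mathscr D$-module is Lagrangian, by the involutivity theorem [SKK73], [Gab81]. The singular support of an étale sheaf need not be. Deligne even showed that, on a surface, every irreducible conical subvariety of dimension two occurs as a component of one (cf. [Bei16, §1]).

This leaves two problems. The first is to find what remains of involutivity in characteristic $p$. The second is to decide whether the two characteristic cycles are actually equal for exponential sums defined over the integers, when $p$ is large.

On the first problem, the only result known to us concerns rank one. A character whose logarithmic and non-logarithmic slopes agree has Swan conductor divisible by $p$ (cf. [Kato89], [Mat97]). On the second, Katz and Laumon obtained stratifications and ranks independent of $p$ (cf. [Katz80], [KL85], and the survey [BKW25]). The ramification itself has been compared in particular situations:

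- Fourier transforms in one variable ([Lau87], [Katz90b]);
- rank one sheaves with clean ramification ([Kato94]);
- Fourier transforms of monodromic sheaves ([Zho24]).

The generic constancy theorem of Hu and Yang [HY18] requires a sheaf defined over the whole base. It does not apply to $\mathscr L_\psi$, which exists in only one characteristic at a time.

We answer both problems, in every rank and dimension, with no assumption of cleanliness or non-degeneracy.

Let us state the results. Let $X$ be a smooth variety over an algebraically closed field $k$ of characteristic $p>0$. Let $\mathscr F$ be a constructible complex on $X$, with coefficients in $\overline{\mathbb Q}_\ell$ or in a finite field of characteristic $\ell\neq p$.

**Theorem 1** (cf. Theorem 3.3.1). *Write $CC(\mathscr F)=\sum_C m_C[C]$. If $C$ is not Lagrangian, then $p$ divides $m_C$.*

It follows that the singular support of a perverse sheaf on a projective variety is Lagrangian once $p$ exceeds an explicit combination of three Euler characteristics (cf. Corollary 3.3.2).

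Theorem 1 rests on a local statement, which extends the rank one result above. Let $K=\kappa((t))$, with $\kappa$ finitely generated over $k$. An irreducible wildly ramified representation $V$ of its Galois group has a slope $r$ and a logarithmic slope $b$, with $b\le r\le b+1$.

**Theorem 2** (cf. Theorem 2.3.1). *Assume that $V$ has finite image and coefficients in $\overline{\mathbb Q}_p$. If $r<b+1$, then the Swan conductor $b\cdot\dim V$ is divisible by $p$.*

Now let $S$ be a smooth scheme over a finitely generated ring $R\subset\mathbb C$, and let $q:\mathbb A^1_S\to S$ be the projection. An $\ell$-adic complex $\mathscr K$ on $\mathbb A^1_S$ defines a holonomic complex $\mathscr K_{\rm dR}=q_!(\mathscr K\otimes e^t)$ on $S_{\mathbb C}$. For each specialization $\sigma$ of $R$ to a finite field with an additive character $\psi$, it also defines an $\ell$-adic complex $\mathscr K_\sigma=q_!(\mathscr K\otimes\mathscr L_\psi)$. Every family of sums
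$$s\longmapsto\sum_{\pi(x)=s}\chi(g(x))\,\psi(f(x)),$$
with $\chi$ of fixed order, is obtained in this way.

**Theorem 3** (cf. Theorem 4.4.1). *For almost all $\sigma$ and all $j$, the characteristic cycle of ${}^pH^j(\mathscr K_\sigma)$ is the reduction of that of $H^j(\mathscr K_{\rm dR})$. In particular the singular support of $\mathscr K_\sigma$ is a union of conormal varieties, independent of $\sigma$.*

On a curve we also determine the action of wild inertia: it is the reduction of the Levelt–Turrittin decomposition (cf. Theorem 4.3.1). The proof of Theorem 3 gives no explicit bound for the excluded primes.

The arguments run as follows. Kedlaya and Xiao express $b$ and $r$ through the radii of convergence of a $p$-adic differential module with several derivations. The inequality $r<b+1$ means that the radius in the direction of $t$ is strictly larger than the smallest radius. At a well chosen generic point, this gap lets us descend by Frobenius once more in $t$ than in the dominant direction. The extra descent produces the factor $p$ of Theorem 2.

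Following Beilinson, we then use a Radon transform to move any component of the characteristic cycle above the generic point of a divisor. This gives Theorem 1. For exponential sums, the case of curves bounds the multiplicities independently of $p$. Theorem 1 then forces every component to be Lagrangian, which is enough to identify it.

**Structure of the paper.** Section 1 states the results on characteristic cycles and ramification that we use. Section 2 proves the local theorem, and Section 3 deduces involutivity modulo $p$. Section 4 treats exponential sums. Section 5 shows that the statements cannot be improved in several natural directions.

## 1. Definitions and notations

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $X$ be a smooth $k$-variety of pure dimension $n\ge1$. The geometric statements of Sections 1.1, 3.1 and 3.2 also hold for $k=\mathbb C$.

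### 1.1. Cones

A *cone* is an irreducible closed subvariety $C\subset T^*X$ of dimension $n$, stable under scaling. Its *base* is its image in $X$, and $\mathbb P(C)$ is its projectivization. For $Z\subset X$ closed and irreducible, $T^*_ZX$ denotes the closure of the conormal bundle of the smooth locus of $Z$. Let $\lambda=\sum\xi_i\,dx_i$ be the Liouville form.

**Definition 1.1.1.** A cone $C$ is *Lagrangian* if $d\lambda$ vanishes on its smooth locus. It is *divisorial of degree $\delta$* if $\mathbb P(C)$ is generically finite and separable, of degree $\delta$, over the base of $C$. The base is then a divisor.

The form $\lambda$ is the contraction of $d\lambda$ with the Euler vector field, which is tangent to $C$. Hence $C$ is Lagrangian if and only if $\lambda$ vanishes on its smooth locus.

**Lemma 1.1.2.** *A divisorial cone $C$ with base $D$ is Lagrangian if and only if $C=T^*_DX$.*

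*Proof.* By separability, $C\to D$ is smooth at a general point $(x,\xi)$. So $\lambda$ vanishes on the tangent space of $C$ at this point exactly when $\xi$ vanishes on $T_xD$. ∎

**Notation 1.1.3.** Let $i:X\to\mathbb P$ be an immersion in a projective space. Let
$$Q=\mathbb P(T^*\mathbb P)=\mathbb P(T^*\mathbb P^\vee)\subset\mathbb P\times\mathbb P^\vee$$
be the incidence variety, with projections $\pi$ and $\pi^\vee$. We set $\operatorname{Rad}(\mathscr F)=\pi^\vee_!\pi^*i_!\mathscr F$. All functors are derived.

Given a cone $C\subset T^*X$, consider the pairs $(x,H)$ with $x\in X\cap H$ such that a local equation of $H$, restricted to $X$, has differential at $x$ in $C$. Their closure in $Q$ is $\mathbb P(C^\vee)$ for a cone $C^\vee\subset T^*\mathbb P^\vee$. The map $C\mapsto C^\vee$ is injective.

We call $i$ *quadratic* if it is an immersion $X\to\mathbb P^M$ followed by the Veronese embedding of degree two.

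### 1.2. Characteristic cycles

Let $\mathscr F$ be a constructible complex with coefficients in a finite field of characteristic $\ell\ne p$. If $X$ is a curve and $y\in X$, we set
$$a_y(\mathscr F)=\operatorname{rank}(\mathscr F)-\chi(\mathscr F_y)+\operatorname{Sw}_y(\mathscr F),$$
each term being an alternating sum over the cohomology sheaves. We use the following results of [Bei16] and [Sai17b, §§5, 7].

**(C1)** The singular support $SS(\mathscr F)$ is a finite union of cones, and $CC(\mathscr F)$ is an integral combination of them. The cycle is additive in $\mathscr F$ and étale local on $X$. Where $\mathscr F$ is lisse, it is a multiple of the zero section. If $\mathscr F$ is perverse, it is effective with support $SS(\mathscr F)$.

**(C2)** The cycle of a perverse sheaf commutes with direct image by a closed immersion $X\to X'$. On cycles this operation is injective and sends $T^*_ZX$ to $T^*_ZX'$.

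**(C3)** The multiplicity of $C^\vee$ in $CC(\operatorname{Rad}\mathscr F)$ is that of $C$ in $CC(\mathscr F)$, up to a sign independent of $C$. If $X$ is projective, every component of $SS(\operatorname{Rad}\mathscr F)$ other than the zero section is $C^\vee$ for a component $C$ of $SS(\mathscr F)$.

**(C4)** Let $\mathscr H$ be a complex on a projective space. Assume that the components $C$ of $SS(\mathscr H)$ other than the zero section are divisorial, with bases $D_C$, degrees $\delta_C$ and multiplicities $m_C$. Then, for a general line $L$ and every $y\in L$,
$$a_y(\mathscr H_{|L})=\pm\sum_{D_C\ni y}m_C\,\delta_C,$$
with a sign depending only on the dimension.

Property (C4) is a case of Saito's formula for non-characteristic pull-back. Indeed a general line meets each $D_C$ transversally, at points where the fibre of $C$ consists of $\delta_C$ lines, none of them conormal to $L$.

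For coefficients in $\overline{\mathbb Q}_\ell$, the cycle is defined by reduction modulo $\ell$, and $SS(\mathscr F)$ is the union of the supports of the cycles $CC({}^pH^j\mathscr F)$ (cf. [UYZ20], [Bar24]). A perverse sheaf has a perverse reduction, and $\operatorname{Rad}$ and $a_y$ commute with reduction. For such a sheaf we apply (C1)–(C4) to its reduction.

The same four properties hold for holonomic algebraic $\mathscr D$-modules over $\mathbb C$, with the irregularity $\operatorname{Irr}_y$ in place of $\operatorname{Sw}_y$ (cf. [Kas03], [Lau83], [Bry86], [Mal91]). For these we write $f^*$ and $f_!$ for the functors that match those of constructible sheaves under the Riemann–Hilbert correspondence. The *stalk* at a point is the pull-back $f^*$ to that point.

### 1.3. Ramification

Let $K=\kappa((t))$, with $\kappa$ finitely generated over $k$. Abbes and Saito define a filtration $(G_K^r)$ and a logarithmic filtration $(G^b_{K,\log})$ of its absolute Galois group. Let $V$ be an irreducible wildly ramified representation with finite image. Its *slope* $r>1$ and its *logarithmic slope* $b>0$ are the largest indices for which these groups act non-trivially. They are rational.

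**(R1)** One has $b\le r\le b+1$. A tame extension of ramification index $e$ multiplies logarithmic slopes by $e$ (cf. [AS02, §3]).

**(R2)** For $r>1$, the group $G_K^r/G_K^{r+}$ is abelian and killed by $p$. The characteristic form of a non-trivial character $\chi$ of this group spans a line
$$L_\chi\subset\Omega^1_{\mathscr O_K}\otimes\bar\kappa=\bar\kappa\,dt\oplus(\Omega^1_\kappa\otimes\bar\kappa),$$
compatibly with Galois conjugation. Let $K'/K$ be a finite separable extension of ramification index $e$. If $L_\chi$ has non-zero image in $\Omega^1_{\mathscr O_{K'}}\otimes\bar\kappa$, then $\chi$ induces a non-trivial character of $G_{K'}^{er}/G_{K'}^{er+}$ (cf. [Sai17a, §2], [Sai23, §4]).

**(R3)** Let $D\subset X$ be a smooth irreducible divisor with local field $K$. Let $\mathscr G$ be a lisse sheaf on $X-D$, extended by zero, and let $V$ be the corresponding representation of $G_K$ over $\overline{\mathbb F}_\ell$. Let $C\neq T^*_DX$ be a divisorial cone of degree one with base $D$. Its multiplicity in $CC(\mathscr G)$ is
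$$(-1)^n\sum_W r(W)\dim W .$$
Here $W$ runs through the wild irreducible constituents of $V$ whose lines $L_\chi$ equal the geometric generic fibre of $C\to D$ (cf. [Sai17a, §3], [Sai17b, Theorem 7.14]).

## 2. Radii of convergence and the local theorem

### 2.1. Radii and Frobenius antecedents

**Setting 2.1.1.** Let $F$ be a complete ultrametric field of characteristic $0$ and residual characteristic $p$, containing $\mu_p$. We are given commuting derivations $\partial_0,\dots,\partial_d$ of $F$ and elements $u_0,\dots,u_d$ such that
$$\partial_i(u_j)=\delta_{ij},\qquad |\partial_j^s/s!|_F\le|u_j|^{-s}\quad(s\ge0).$$

A *differential module* is a finite dimensional $F$-vector space $N$ with commuting actions of the $\partial_j$ satisfying the Leibniz rule. Put $\omega=|p|^{1/(p-1)}$. For $N\ne0$, the *radius in the direction $j$* is
$$\mathcal R_j(N)=\frac{\omega\,|u_j|^{-1}}{|\partial_j|_{{\rm sp},N}}\in\;]0,1],$$
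where $|\cdot|_{\rm sp}$ denotes the spectral norm.

**Proposition 2.1.2** (Frobenius antecedent). *Assume that $\mathcal R_j(N)>\omega$. The series*
$$\sum_{s\ge0}\frac{((\zeta-1)u_j)^s}{s!}\,\partial_j^s,\qquad\zeta\in\mu_p,$$
*define actions of $\mu_p$ on $F$ and $N$. Let $F'$ and $N'$ be the invariants. Replace $(u_j,\partial_j)$ by $(u_j^p,\ \partial_j/(pu_j^{p-1}))$ and keep the other pairs. Then $F'$ satisfies Setting 2.1.1, $N'$ is a differential module over $F'$, and*
$$N=F\otimes_{F'}N',\qquad\mathcal R_j(N')=\mathcal R_j(N)^p,\qquad\mathcal R_i(N')=\mathcal R_i(N)\quad(i\ne j).$$

*Proof.* For the single derivation $\partial_j$, this is the theorem of Christol and Dwork [CD94], in the form given in [KX10, §1.4]. Let $i\neq j$. Since $\partial_i$ commutes with $\partial_j$ and kills $u_j$, it commutes with $\mu_p$, and so preserves $F'$ and $N'$. For the action of $\partial_i$, the space $N=\bigoplus_{a=0}^{p-1}u_j^aN'$ is a sum of $p$ copies of $N'$. The two spectral norms therefore agree. ∎

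**Lemma 2.1.3.** *Let $N$ be an irreducible differential module with $\mathcal R_j(N)<\omega$. Then*
$$\bigl(\omega/\mathcal R_j(N)\bigr)^{\dim N}\in|F^\times|.$$

*Proof.* Put $\nu=|\partial_j|_{{\rm sp},N}$. By assumption $\nu>|u_j|^{-1}=|\partial_j|_F$. Decompose $N$ by the radii of the single derivation $\partial_j$ (cf. [Ked22, §6.6]). We obtain $N=N_1\oplus N_2$, where $N_1\neq0$, every $\partial_j$-constituent of $N_1$ has spectral norm $\nu$, and $N_2$ has smaller spectral norm. We claim that
$$N_2=\{v\in N:\ \limsup_s|\partial_j^sv|^{1/s}<\nu\}.$$
One inclusion is clear. For the other, the Leibniz rule shows that such a $v$ generates a $\partial_j$-module of spectral norm less than $\nu$, and this module lies in $N_2$.

The other derivations are bounded and commute with $\partial_j$, so they preserve $N_2$. By irreducibility, $N_2=0$.

Choose a cyclic vector for $\partial_j$, annihilated by a monic operator $P$ of order $\dim N$. The Newton polygon of $P$ computes those spectral norms of constituents that exceed $|\partial_j|_F$ (cf. [CD94], [Ked22, §6.5]). They all equal $\nu$, so the constant term of $P$ has absolute value $\nu^{\dim N}$. Since $\omega/\mathcal R_j(N)=\nu|u_j|$, the lemma follows. ∎

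### 2.2. The differential module of a representation

Let $K=\kappa((t))$ be as in Section 1.3. Let $V$ be an irreducible wildly ramified representation of $G_K$ over $\overline{\mathbb Q}_p$, with finite image. Choose a field of definition, finite over $\mathbb Q_p(\mu_p)$, with ring of integers $\mathscr O$ and residue field $\mathbb F\subset k$.

Let $\mathbf K$ be the fraction field of $\mathscr O\otimes_{W(\mathbb F)}C_\kappa$, where $C_\kappa$ is a Cohen ring of $\kappa$. Let $u_1,\dots,u_d\in C_\kappa$ lift a $p$-basis. For $0<\eta<1$, let $F_\eta$ be the completion of $\mathbf K(T)$ for the Gauss norm with $|T|=\eta$. With $u_0=T$, this field satisfies Setting 2.1.1.

Kedlaya attaches to $V$ a differential module of rank $\dim V$ on an annulus $\eta_0<|T|<1$. We denote its scalar extension to $F_\eta$ by $M_\eta$.

**Theorem 2.2.1** (Kedlaya [Ked07], Xiao [Xia10, §2.3 and Theorem 4.4.1]). *For all $\eta$ close enough to $1$, every irreducible constituent $N$ of $M_\eta$ satisfies*
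$$\min\bigl(\mathcal R_0(N),\mathcal R_1(N),\dots,\mathcal R_d(N)\bigr)=\eta^{b},\tag{2.1}$$
$$\min\bigl(\eta\,\mathcal R_0(N),\mathcal R_1(N),\dots,\mathcal R_d(N)\bigr)=\eta^{r}.\tag{2.2}$$

### 2.3. Divisibility of the Swan conductor

**Theorem 2.3.1.** *Let $V$ be as in Section 2.2. If $r<b+1$, then $b\cdot\dim V\in p\mathbb Z$.*

*Proof.* Set $c=\max(r-1,\,b/p)$, so that $0<c<b$. For an integer $h\geq1$, the inequalities
$$\eta^{bp^h}<\omega<\eta^{cp^h}\tag{2.3}$$
define a non-empty open interval, whose end points tend to $1$ as $h$ grows. Choose $h$ so large that Theorem 2.2.1 applies on this interval. Then choose $\eta$ in it with $\eta\notin|p|^{\mathbb Q}$.

Let $N$ be an irreducible constituent of $M_\eta$. By (2.2),
$$\mathcal R_0(N)\ge\eta^{r-1}\ge\eta^c>\eta^b .$$
By (2.1), there is therefore an index $j\ge1$ with $\mathcal R_j(N)=\eta^b$.

We have $\mathcal R_0(N)^{p^h}>\omega$ by (2.3). So we can apply Proposition 2.1.2 in the direction $0$, and do so $h+1$ times. The resulting field is the completion of $\mathbf K(T^{p^{h+1}})$, and the radius in the direction $j$ is unchanged.

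We also have $\eta^{bp^{h-1}}\ge\eta^{cp^h}>\omega$. So we can next apply the proposition $h$ times in the direction $j$.

We obtain a subfield $F''\subset F_\eta$ and a differential module $N''$ over it, with $N=F_\eta\otimes_{F''}N''$. In particular $N''$ is irreducible and has the same dimension as $N$. Moreover
$$|F''^{\times}|\subset|p|^{\mathbb Q}\cdot\eta^{p^{h+1}\mathbb Z},\qquad\mathcal R_j(N'')=\eta^{bp^h}<\omega .$$
Lemma 2.1.3 gives
$$\eta^{\,bp^h\dim N}\in|p|^{\mathbb Q}\cdot\eta^{p^{h+1}\mathbb Z}.$$
Since $b$ is rational and $\eta\notin|p|^{\mathbb Q}$, we conclude that $b\dim N\in p\mathbb Z$. It remains to sum over the constituents of $M_\eta$. ∎

### 2.4. Notes

Reading a conductor on the Newton polygon of a Frobenius antecedent is the standard proof of the differential Hasse–Arf theorem of Christol–Mebkhout and Kedlaya (cf. [Ked07], [Ked22]). The new step here is the choice (2.3), which allows different numbers of descents in two directions.

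## 3. Involutivity modulo $p$

### 3.1. A transversality lemma

The following lemma is a form of the argument used by Deligne to prove that the characteristic cycle has integral coefficients (cf. [Sai17b, §5]). We give the proof because we need to locate the exceptional case.

**Lemma 3.1.1.** *Let $T$ be a vector space of dimension $n$ over $k$, and let $W\subset T\oplus T^*$ have dimension $n$. Assume that the characteristic is not $2$, or that $W$ is not Lagrangian. Then there is a non-zero quadratic form on $T$ whose polar form $A:T\to T^*$ has graph transversal to $W$.*

*Proof.* Transversality is an open condition, so we may ignore the word "non-zero". Let $W_1\subset T$ be the projection of $W$, and let $W_2\subset T$ be the annihilator of $W\cap T^*$. These spaces have the same dimension. Define a pairing $B:W_1\times W_2\to k$ by $B(v,w)=\xi(w)$ for $(v,\xi)\in W$.

The space $W$ is Lagrangian exactly when $W_1=W_2$ and $B$ is symmetric. The graph of $A$ is transversal to $W$ exactly when $A-B$ is perfect on $W_1\times W_2$. If $A$ itself is perfect there, then so is $sA-B$ for a general scalar $s$.

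Choose a basis $e_1,\dots,e_a$ of $W_1\cap W_2$. Complete it by $v_1,\dots,v_c$ to a basis of $W_1$, and by $w_1,\dots,w_c$ to a basis of $W_2$. Extend all these vectors to a basis of $T$. Every symmetric matrix with zero diagonal is a polar form. We describe such a matrix by listing the pairs of basis vectors on which it equals $1$, all other entries being $0$.

- If $a$ is even, take the pairs $(e_{2i-1},e_{2i})$ and $(v_i,w_i)$.
- If $a$ is odd and $c>0$, take the pairs $(e_{2i-1},e_{2i})$, the pairs $(v_i,w_i)$ for $i\ge2$, and the pairs $(e_a,v_1)$ and $(e_a,w_1)$.

In both cases $A$ is perfect on $W_1\times W_2$.

There remains the case where $W_1=W_2$ and $a$ is odd. If the characteristic is not $2$, take a form that is non-degenerate on $W_1$. In characteristic $2$, the assumption says that $B$ is not symmetric, hence not alternating. Choose the basis so that $B(e_a,e_a)\ne0$, and take the pairs $(e_{2i-1},e_{2i})$. The coefficient of $s^{a-1}$ in $\det(sA-B)$ is then $B(e_a,e_a)$, so this determinant is non-zero for general $s$. ∎

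### 3.2. Reduction to a divisor

**Proposition 3.2.1.** *Let $i:X\to\mathbb P$ be a quadratic immersion, and let $C\subset T^*X$ be a cone.*

*i) $C^\vee$ is Lagrangian if and only if $C$ is.*

*ii) If the characteristic is not $2$, or if $C$ is not Lagrangian, then $C^\vee$ is divisorial.*

*Proof.* We may shrink $X$ around the generic point of the base of $C$, and assume that $X\subset\mathbb A^M$. Then $\mathbb P^\vee$ is the space of lines in the vector space $E$ of polynomials of degree at most $2$. Let $C^\circ$ be the smooth locus of $C$, and set
$$Z=\{(x,f)\in X\times(E-\{0\}):\ f(x)=0,\ d(f_{|X})(x)\in C^\circ\}.$$
Since $E$ surjects onto the $1$-jets at every point, $Z\to C^\circ$ is smooth and dominant. On the other hand, $Z$ is a $\mathbb G_m$-torsor over a dense open subset of $\mathbb P(C^\vee)$.

i) The covector on $\mathbb P^\vee$ attached to $(x,f)$ is $\dot f\mapsto\dot f(x)$, up to a scalar. Hence $C^\vee$ is Lagrangian if and only if $\dot f(x)=0$ for every tangent vector $(\dot x,\dot f)$ of $Z$. Differentiating $f(x)=0$ gives
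$$\dot f(x)=-df(\dot x).$$
The right hand side is the pull-back of $-\lambda$ by the smooth map $Z\to C^\circ$. This proves i).

ii) Choose $(x,\xi)\in C^\circ$. In characteristic $2$, choose it so that the tangent space $W$ of $C$ is not Lagrangian. Choose affine linear functions on $\mathbb A^M$ that form étale coordinates on $X$ centered at $x$. In these coordinates, let $f\in E$ be the sum of the linear form $\xi$ and of the quadratic form given by Lemma 3.1.1.

The graph of $df$ meets $C$ transversally at $(x,\xi)$. So $(x,[f])$ is a reduced isolated point of its fibre under $\mathbb P(C^\vee)\to\mathbb P^\vee$. This morphism is therefore unramified on a dense open subset. ∎

### 3.3. The main theorem

**Theorem 3.3.1.** *Let $\mathscr F$ be a constructible complex on $X$, and let $C\subset T^*X$ be a cone which is not Lagrangian. Then the multiplicity $m$ of $C$ in $CC(\mathscr F)$ is divisible by $p$.*

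*Proof.* By reduction modulo $\ell$, we may assume that the coefficient field is finite. We may also assume that $X$ is affine.

*Step 1. Reduction to a Galois representation.* Choose a quadratic immersion. By (C3) and Proposition 3.2.1, we may replace $(X,\mathscr F,C)$ by $(\mathbb P^\vee,\operatorname{Rad}\mathscr F,C^\vee)$. Thus we may assume that $C$ is divisorial, with base $D$.

Pass to an étale neighborhood of the generic point of $D$ that splits $\mathbb P(C)\to D$, and replace $C$ by a component of its inverse image. Then $C$ has degree one. After shrinking, $D$ is smooth and irreducible, and the cohomology sheaves of $\mathscr F$ are lisse on $D$ and on $X-D$.

By Lemma 1.1.2 we have $C\ne T^*_DX$. So the restriction of $\mathscr F$ to $D$ does not contribute to $m$. By additivity and (R3), $m$ is a signed sum of numbers $r\dim W$. Here $W$ is an irreducible representation of $G_K$ over $\overline{\mathbb F}_\ell$, of slope $r>1$, whose lines $L_\chi$ differ from $\bar\kappa\,dt$. Since $m$ is an integer, it is enough to prove that
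$$r\dim W\in p\,\mathbb Z_{(p)}.\tag{3.1}$$

*Step 2. The two slopes agree.* Choose a finite tame extension $K'/K$, of ramification index $e$, such that $G_{K'}$ acts on $W$ through a $p$-group. Let $W'$ be an irreducible constituent of this action, with logarithmic slope $b'$.

The lines $L_\chi$ have non-zero projection to $\Omega^1_\kappa\otimes\bar\kappa$. A tame extension has separable residue extension, so their images in it remain non-zero. By (R2), $W'$ has slope $er$, and its constituents have slope $e'er$ after any further tame extension of index $e'$. By (R1),
$$e'b'\le e'er\le e'b'+1$$
for every $e'$ prime to $p$. Hence $b'=er$.

*Step 3. Conclusion.* An irreducible representation of a finite $p$-group in characteristic $\ell$ lifts to characteristic $0$, with the same dimension and the same kernel. We may regard the lift of $W'$ as an irreducible representation over $\overline{\mathbb Q}_p$. Its slopes depend only on its kernel, so both equal $er$. Theorem 2.3.1 gives $er\dim W'\in p\mathbb Z$. Summing over $W'$, and using that $e$ is prime to $p$, we obtain (3.1). ∎

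**Corollary 3.3.2.** *Let $X\subset\mathbb P^M$ be smooth and projective, let $\mathscr F$ be a perverse sheaf on $X$, and let $H,H'$ be general quadrics. Set*
$$c(\mathscr F)=\bigl|\chi(X,\mathscr F)-2\chi(X\cap H,\mathscr F)+\chi(X\cap H\cap H',\mathscr F)\bigr|.$$
*If $p>\max(2,c(\mathscr F))$, then every component of $SS(\mathscr F)$ is Lagrangian.*

*Proof.* Let $L$ be the pencil spanned by $H$ and $H'$, and put $\mathscr H=(\operatorname{Rad}\mathscr F)_{|L}$. This complex has rank $\chi(X\cap H,\mathscr F)$ and Euler characteristic $\chi(X,\mathscr F)+\chi(X\cap H\cap H',\mathscr F)$. The Grothendieck–Ogg–Shafarevich formula gives $c(\mathscr F)=|\sum_ya_y(\mathscr H)|$.

By Proposition 3.2.1, (C3) and (C4), this number is a combination of all the multiplicities of $CC(\mathscr F)$, with positive integral coefficients. The multiplicities are positive by (C1). They therefore lie strictly between $0$ and $p$, and Theorem 3.3.1 applies. ∎

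## 4. The characteristic cycle of an exponential sum

### 4.1. The two realizations

**Setting 4.1.1.** Fix an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. Let $R\subset\mathbb C$ be a finitely generated ring containing $1/\ell$, and let $S$ be a separated $R$-scheme of finite type. Let $q:\mathbb A^1_S\to S$ be the projection, and let $\mathscr K\in D^b_c(\mathbb A^1_S,\overline{\mathbb Q}_\ell)$.

A *specialization* $\sigma$ of $R$ is a homomorphism to a finite field $\mathbb F$, together with a non-trivial additive character $\psi$ of $\mathbb F$. For an $R$-scheme $Y$, we write $Y_\sigma=Y\otimes_R\overline{\mathbb F}$. On $S_\sigma$ we define
$$\mathscr K_\sigma=q_!(\mathscr K\otimes\mathscr L_\psi(t)).$$

For a function $g$, let $\mathscr E^g$ be the connection $d+dg$. Over $\mathbb C$, the complex $\mathscr K$ corresponds to a regular holonomic complex $\operatorname{RH}(\mathscr K)$. On $S_{\mathbb C}$ we define
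$$\mathscr K_{\rm dR}=q_!(\operatorname{RH}(\mathscr K)\otimes\mathscr E^t).$$

Both constructions commute with $f^*$ and $f_!$ for morphisms $f$ of $R$-schemes. Translating $\mathscr K$ by a function $g$ on $S$ twists them by $\mathscr L_\psi(g)$ and $\mathscr E^g$ respectively. The sums of the introduction correspond to $\mathscr K=(\pi,f)_!\mathscr L_\chi(g)$. This way of recording them over the integers is due to Katz [Katz80].

**Definition 4.1.2.** To *enlarge* $R$ is to replace it by a finitely generated ring $R'$ with $R\subset R'\subset\mathbb C$. A property holds for *almost all* $\sigma$ if it holds for all specializations of some enlargement.

**Remark 4.1.3.** By Chevalley's theorem, every specialization of $R$ outside a proper closed subset of $\operatorname{Spec}R$ extends to $R'$, after a finite extension of $\mathbb F$. One composes $\psi$ with the trace, and $\mathscr K_\sigma$ does not change. For $R=\mathbb Z[1/\ell]$, the definition thus covers every sufficiently large prime and every $\psi$.

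### 4.2. Stalks

The next lemma is essentially contained in [Katz80] and [KL85].

**Lemma 4.2.1.** *After enlarging $R$, there is a finite partition of $S$ into smooth $R$-schemes $S_\alpha$ with the following properties.*

*i) The cohomology sheaves of $\mathscr K$ are tame on every geometric fibre of $q$.*

*ii) For every $\sigma$, the cohomology sheaves of $\mathscr K_\sigma$ are lisse on $S_{\alpha,\sigma}$.*

*iii) The stalks of $\mathscr K_{\rm dR}$ and of all the $\mathscr K_\sigma$ along $S_\alpha$ have the same Euler characteristic.*

*Proof.* We use noetherian induction in characteristic $0$ and then spread out. We may take $R$ regular and each $S_\alpha$ connected, with a closed subscheme $Z_\alpha\subset\mathbb A^1_{S_\alpha}$, finite étale over $S_\alpha$, such that the cohomology sheaves of $\mathscr K$ are lisse on $Z_\alpha$ and on its complement. The generic point of $S_\alpha$ has characteristic $0$, so Abhyankar's lemma gives i).

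For ii) and iii), we may assume that $\mathscr K$ is a lisse sheaf of rank $\rho$ on one of these two pieces, extended by zero. The case of $Z_\alpha$ is clear.

In the other case, on each fibre, $\mathscr K\otimes\mathscr L_\psi(t)$ is tame along $Z_\alpha$ and has Swan conductor $\rho$ at infinity. Deligne's semicontinuity theorem [Lau81] gives ii). By the Grothendieck–Ogg–Shafarevich formula, the Euler characteristic of each stalk is $-\rho\deg Z_\alpha$. Over $\mathbb C$ the irregularity at infinity is also $\rho$, and Deligne's index formula [Del70] gives the same number. ∎

Assume from now on that $S$ is smooth over $R$. There is a $t$-structure on $D^b_c(\mathbb A^1_S,\overline{\mathbb Q}_\ell)$ whose heart consists of the complexes that are perverse on every geometric fibre over $\operatorname{Spec}R$ (cf. [HS23, Theorem 1.1]). We call such complexes *relatively perverse*. We denote the cohomology objects of $\mathscr K$ for this $t$-structure by $\mathscr K^j$.

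**Lemma 4.2.2.** *One has $H^j(\mathscr K_{\rm dR})=(\mathscr K^j)_{\rm dR}$. For almost all $\sigma$, one has ${}^pH^j(\mathscr K_\sigma)=(\mathscr K^j)_\sigma$.*

*Proof.* It is enough to show that both realizations of a relatively perverse $\mathscr K$ lie in perverse degree $0$. They lie in degrees $\ge0$ because $q$ is affine.

Let $s$ be a general point of an irreducible subvariety of dimension $d$ of $S_\sigma$ or $S_{\mathbb C}$. Consider the ordinary cohomology sheaves of $\mathscr K$ on $q^{-1}(s)$. They vanish in degrees $>-d$, and have finite support in degree $-d$. They are tame by Lemma 4.2.1, respectively regular. After the exponential twist they have slope $1$ at infinity, so their $H^2_c$ vanishes.

The stalk at $s$ of each realization therefore lies in degrees $\le-d$. This is the condition for lying in perverse degrees $\le0$. ∎

### 4.3. Wild inertia on a curve

Let $S$ be a smooth projective curve over $R$ with geometrically connected fibres. Let $y\in S(R)$, with local parameter $z$, and fix $j$. For a suitable $e$ and $w=z^{1/e}$, the formal connection defined by $H^j(\mathscr K_{\rm dR})$ at $y$ has a Levelt–Turrittin decomposition
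$$\bigoplus_{\varphi\in\Phi}\mathscr E^\varphi\otimes M_\varphi,\qquad\Phi\subset w^{-1}\mathbb C[w^{-1}],$$
where $M_\varphi$ is regular of rank $n_\varphi$.

**Theorem 4.3.1.** *For almost all $\sigma$, the wild inertia group at $y$ acts on the generic stalk of ${}^pH^j(\mathscr K_\sigma)$ as*
$$\bigoplus_{\varphi\in\Phi}\mathscr L_\psi(\varphi)^{\oplus n_\varphi}.$$

*Proof.* By Lemma 4.2.2, we may replace $\mathscr K$ by $\mathscr K^j$. We pull back to a covering on which $w$ is a local parameter. This does not change the wild inertia group when $p\nmid e$.

After enlarging $R$, there are disjoint sections $y=y_0,y_1,\dots,y_s$, with $s\ge1$, on whose complement $U$ both realizations are lisse. Up to the same shift, they are a sheaf $\mathscr F$ and a connection $M$. By Lemma 4.2.1, they have the same rank $\rho=\sum n_\varphi$.

*Step 1. Equality of conductors.* Fix a function $g$ on $U$. Translate $\mathscr K_{|U}$ by $g$, take its direct image with compact support to $\mathbb A^1_R$, and apply Lemma 4.2.1 iii). For almost all $\sigma$, we find that $\mathscr F\otimes\mathscr L_\psi(g)$ and $M\otimes\mathscr E^g$ have the same Euler characteristic. The two index formulas give
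$$\sum_{i=0}^s\operatorname{Sw}_{y_i}(\mathscr F\otimes\mathscr L_\psi(g))=\sum_{i=0}^s\operatorname{Irr}_{y_i}(M\otimes\mathscr E^g).\tag{4.1}$$
Taking $g=0$, we obtain a bound $B$, independent of $\sigma$, for all the slopes of $\mathscr F$ and $M$.

We isolate $y$ by the usual device of a very ramified twist. Given $\theta\in w^{-1}\mathbb C[w^{-1}]$, choose by Riemann–Roch a function $g$ with polar part $-\theta$ at $y$ and with a pole of order $d_i>B$ at each other $y_i$. Enlarge $R$ so that $g$ is defined over it, and so that the $d_i$ and the corresponding leading coefficients are invertible. The terms of index $i\ge1$ in (4.1) then equal $\rho d_i$ on both sides. Hence, for each fixed $\theta$ and almost all $\sigma$,
$$\operatorname{Sw}_y(\mathscr F\otimes\mathscr L_\psi(-\theta))=\operatorname{Irr}_y(M\otimes\mathscr E^{-\theta}).\tag{4.2}$$

*Step 2. Identification of the constituents.* Choose $c\in\mathbb C^\times$ such that $\varphi+c/w\notin\Phi$ for all $\varphi\in\Phi$. We use (4.2) for the finitely many elements $\varphi$ and $\varphi+c/w$. When $\theta$ passes from $\varphi$ to $\varphi+c/w$, its right hand side increases by exactly $n_\varphi$.

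Let $W$ run through the irreducible constituents of $\mathscr F$ under wild inertia, counted with multiplicity. Denote by $\beta(W,\theta)$ the Swan slope of $W\otimes\mathscr L_\psi(-\theta)$. Since $\mathscr L_\psi(c/w)$ has slope at most $1$, we have
$$\beta(W,\varphi+c/w)\le\max(1,\beta(W,\varphi)).$$
Therefore
$$n_\varphi\le\sum_W\dim W\cdot\max\bigl(0,\,1-\beta(W,\varphi)\bigr).\tag{4.3}$$

For almost all $\sigma$, the character $\mathscr L_\psi(\varphi-\varphi')$ has slope at least $1$ whenever $\varphi\ne\varphi'$ in $\Phi$. So each $W$ satisfies $\beta(W,\varphi)<1$ for at most one $\varphi$.

Now sum (4.3) over $\Phi$. The left hand side is $\rho$, and the right hand side is at most $\sum_W\dim W=\rho$. Equality must hold throughout. Thus each $W$ satisfies $\beta(W,\varphi)=0$ for some $\varphi$, which means $W\simeq\mathscr L_\psi(\varphi)$. Equality in (4.3) shows that this character occurs $n_\varphi$ times. ∎

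**Corollary 4.3.2.** *For almost all $\sigma$, one has $a_y(\mathscr K_\sigma)=a_y(\mathscr K_{\rm dR})$.*

*Proof.* The ranks and the Euler characteristics of the stalks agree by Lemma 4.2.1. The Swan conductor equals the irregularity by Theorem 4.3.1. ∎

### 4.4. Comparison in every dimension

Let $S$ be any smooth $R$-scheme as in Setting 4.1.1. By the involutivity theorem over $\mathbb C$, we can write
$$CC(H^j(\mathscr K_{\rm dR}))=\sum_am_{j,a}\,[T^*_{Z_a}S_{\mathbb C}].$$
We enlarge $R$ so that the $Z_a$ have models over $R$ with geometrically integral fibres.

**Theorem 4.4.1.** *For almost all $\sigma$ and all $j$,*
$$CC({}^pH^j(\mathscr K_\sigma))=\sum_am_{j,a}\,[T^*_{Z_{a,\sigma}}S_\sigma].$$

*Proof.* The statement is local, so we may assume that $S$ is closed in $\mathbb A^M_R$, with $M\geq1$. Extending by zero and using (C2), we reduce to $S=\mathbb P^M_R$. By Lemma 4.2.2, we may assume that both realizations lie in perverse degree $0$. Write
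$$CC(\mathscr K_{\rm dR})=\sum_am_a[C_a],\qquad C_a=T^*_{Z_a}S_{\mathbb C},\quad m_a>0.$$
We discard the primes $p\le\max(2,\max_am_a)$.

*Step 1. The Radon transform.* Embed $S$ in $\mathbb P$ by the Veronese embedding of degree two. Let $\mathscr H$ be the complex on $\mathbb A^1\times\mathbb P^\vee$ obtained by applying $\operatorname{Rad}$ to $\mathscr K$ over $R$. Then
$$\mathscr H_\sigma=\operatorname{Rad}(\mathscr K_\sigma),\qquad\mathscr H_{\rm dR}=\operatorname{Rad}(\mathscr K_{\rm dR}).$$

By Proposition 3.2.1 and Lemma 1.1.2, $C_a^\vee$ is the conormal variety of an irreducible divisor $D_a$, and these divisors are distinct. This identity spreads out: for almost all $\sigma$,
$$(T^*_{Z_{a,\sigma}}S_\sigma)^\vee=T^*_{D_{a,\sigma}}\mathbb P^\vee_\sigma .\tag{4.4}$$
By Lemma 4.2.1, we can add finitely many divisors to the list, with $m_a=0$, so that every $\mathscr H_\sigma$ is lisse outside $\bigcup_aD_{a,\sigma}$. We may assume that the $D_{a,\sigma}$ are integral and distinct.

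Let $C$ be a component of $SS(\mathscr K_\sigma)$, with multiplicity $m_C>0$. Since $p\ne2$, the cone $C^\vee$ is divisorial, of some degree $\delta_C$. By (C3) it occurs in $CC(\mathscr H_\sigma)$, so its base is one of the $D_{a,\sigma}$. Let $\Sigma_a$ be the set of those $C$ for which this base is $D_{a,\sigma}$.

*Step 2. A uniform bound for the multiplicities.* We claim that, for almost all $\sigma$,
$$\sum_{C\in\Sigma_a}m_C\,\delta_C=m_a.\tag{4.5}$$
The lines that are general for $\mathscr H_\sigma$ may depend on $\sigma$, so we work with the generic line.

Let $G$ be the Grassmannian of lines in $\mathbb P^\vee_R$. Choose a complex line $L$ lying above the generic point of $G$, and points $y_a\in L\cap D_a$. The characteristic variety of $\mathscr H_{\rm dR}$ is defined over $R$, so $L$ is general for it. By (C3) and (C4),
$$|a_{y_a}(\mathscr H_{{\rm dR}|L})|=m_a.$$
Apply Corollary 4.3.2 to $\mathscr H_{|L}$. We obtain an enlargement $R'$, over which $L$ and the $y_a$ are defined, such that
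$$|a_{y_a}(\mathscr H_{\sigma'|L_{\sigma'}})|=m_a\tag{4.6}$$
for every specialization $\sigma'$ of $R'$.

The morphism $\operatorname{Spec}R'\to G$ is dominant, so its image contains a dense open subset. After inverting an element of $R$, this open subset meets every fibre of $G\to\operatorname{Spec}R$. These fibres are geometrically irreducible. Hence every specialization $\sigma$ of $R$ extends, as in Remark 4.1.3, to a specialization $\sigma'$ for which $L_{\sigma'}$ is general for $\mathscr H_\sigma$. Now (C3), (C4) and (4.6) give (4.5).

*Step 3. Identification of the components.* By (4.5), we have $0<m_C\le m_a<p$ for every $C\in\Sigma_a$. Theorem 3.3.1 shows that $C$ is Lagrangian. By Proposition 3.2.1 and Lemma 1.1.2, it follows that
$$C^\vee=T^*_{D_{a,\sigma}}\mathbb P^\vee_\sigma,\qquad\delta_C=1 .$$
Since $C\mapsto C^\vee$ is injective, $\Sigma_a$ has at most one element. By (4.5), it is empty when $m_a=0$, and otherwise its element has multiplicity $m_a$. By (4.4), this element is $T^*_{Z_{a,\sigma}}S_\sigma$. ∎

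## 5. Some counterexamples

### 5.1. The excluded primes

Let $X=\mathbb A^2$, with coordinates $(x,y)$, and let $D=\{x=0\}$. Let $\mathscr F_m$ be the extension by zero of $\mathscr L_\psi(y/x^m)$. We describe the part of $CC(\mathscr F_m)$ with base $D$ (cf. [Sai17a, §2]).

If $p\nmid m$, it is $(m+1)[T^*_DX]$, as for the connection $\mathscr E^{y/x^m}$.

If $p\mid m$ and $(p,m)\ne(2,2)$, it is $m[C]$, where $C$ is spanned by $dy$ along $D$. This cone is not Lagrangian.

Theorem 4.4.1 therefore fails at such primes, although the function and its polar divisor have good reduction. Taking $m=p$ odd, we also see that $p$ cannot be replaced by $p^2$ in Theorem 3.3.1.

### 5.2. Lagrangian components need not be conormal

Let $\Gamma\subset\mathbb P^2$ be the Fermat curve of degree $p+1$. Its Gauss map is purely inseparable of degree $p$. By (C3), the Radon transform of the constant sheaf on $\Gamma$ has a component of multiplicity $\pm1$ whose projectivization has degree $p$ over the dual curve. This component is Lagrangian by Theorem 3.3.1, but it is not a conormal variety. So "Lagrangian" cannot be replaced by "conormal" in that theorem.

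### 5.3. Notes

For odd $p$, the external product of $s$ copies of $\mathscr F_p$ has a component of multiplicity $p^s$, on which $d\lambda$ has rank $2s$. One may ask whether rank $2s$ always forces divisibility by $p^s$. Theorem 3.3.1 is the case $s=1$, and we do not prove the higher cases.
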